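\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage{microtype}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{definition}
\newtheorem{construction}[Thm]{Construction}

\newcommand{\QIC}{\operatorname{QIC}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\win}{\operatorname{win}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathbb I}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\sG}{\mathsf G}
\newcommand{\sR}{\mathsf R}
\newcommand{\proofstep}[1]{\par\medskip\noindent\textit{#1}\enspace}

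\title{The Exact Communication Threshold for Parallel Repetition\\ with Entangled Players}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suruga recently identified the communication rate at which two classical players stop being able to win all $n$ independent instances of a finite game. We identify this rate for players who share unlimited entanglement and exchange quantum messages in arbitrarily many rounds.

For every finite total relation $g$ and every input distribution $\mu$, the threshold is the zero-error quantum information complexity $\QIC_\mu(g,0)$. Above it, the success probability can be made to tend to one. At any fixed rate below it, the success probability is at most $2^{-\Omega(n/\log n)}$. More generally, $\QIC_\mu(g,\varepsilon)$ is the threshold for solving all but an $\varepsilon$ fraction of the instances. For functions and protocols with $r$ messages, the bound on solving all instances improves to $2^{-\Omega(n/\log(r+2))}$. These results determine the amortized entanglement-assisted communication complexity under global error, in both the distributional and the worst-case setting.
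\end{abstract}

\section{Introduction}
\label{sec:introduction}

Let $g$ be a finite total relation, viewed as a two-player game with question distribution $\mu$. If the game cannot be won with probability arbitrarily close to one, then players who do not communicate win $n$ independent copies with exponentially small probability. This was proved for classical players in Refs.~\cite{Raz98,Hol07}, and recently for entangled players in Ref.~\cite{OAI26a}; see also Refs.~\cite{Son26,Jai26}.

Ref.~\cite{Sur26b} determined how much communication the classical statement tolerates. The decay persists at every rate below the zero-error information complexity $\mathrm{IC}_\mu(g,0)$ and disappears at every rate above it. That theorem covers players who share randomness, and its proof depends on a classical transcript that can be conditioned on success.

For entangled players, the general tools leave a gap. A protocol with $c$ qubits of communication can be made silent at a factor $4^{-c}$ in success probability, so the repetition theorem survives a small communication rate. On the other hand, Ref.~\cite{Tou15} shows that a rate below the quantum information complexity forces a constant \emph{expected} fraction of wrong answers. This does not exclude a protocol that solves all instances half of the time. We therefore ask:
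\begin{quote}
\emph{Is there a sharp communication threshold for entangled players, and where does it lie?}
\end{quote}
The problem of finding exact rates and exponential strong converses for two-way quantum protocols is raised in Ref.~\cite{Sur26a}. We show that the threshold exists for all $g$ and $\mu$ and equals the zero-error quantum information complexity.

\subsection{Our results and consequences}

Protocols may use any finite-dimensional entangled state and any number of quantum messages. We write $\QIC_\mu(g,\varepsilon)$ for the quantum information complexity of $g$ with error at most $\varepsilon$ under $\mu$. Section~\ref{sec:setting} contains the definitions. The following is the case $\varepsilon=0$ of Theorem~\ref{thm:converse}.

\begin{Thm}[Main result]\label{thm:intro}
Let $0\le R<\QIC_\mu(g,0)$. There is $\kappa=\kappa(g,\mu,R)>0$ such that, for all $n\ge1$, any entanglement-assisted protocol $\Pi_n$ for $g^n$ with at most $nR$ qubits of communication satisfies
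\[
 \Pr_{\mu^{\otimes n}}[\Pi_n\text{ solves all $n$ instances}]
 \le 2^{-\kappa n/\log(n+1)} .
\]
If $g$ asks both players to output the value of a function and $\Pi_n$ has $r$ messages, the probability is at most $2^{-\kappa n/\log(r+2)}$.
\end{Thm}

The full theorem gives the first bound for solving all but $\varepsilon n$ instances, at every rate below $\QIC_\mu(g,\varepsilon)$. Each of these thresholds is attained (Proposition~\ref{prop:upper}).

The threshold is exact and carries no condition on the relation, the distribution or the rounds. The decay, however, is weaker than the classical $2^{-\Omega(n)}$ of Ref.~\cite{Sur26b} by a logarithm in the exponent, except for functions with boundedly many messages. We do not know whether this logarithm can be removed, and we do not make $\kappa$ explicit. Since the classical and quantum thresholds are different quantities, neither theorem implies the other.

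\paragraph{Consequences.}
Let $Q^*_{\mu^{\otimes n},\varepsilon}(g^n)$ and $Q^*_\varepsilon(g^n)$ be the distributional and worst-case entanglement-assisted complexities of $g^n$, where one wrong coordinate counts as failure. For every fixed $0<\varepsilon<1$ we obtain
\[
 \lim_{n\to\infty}\frac{Q^*_{\mu^{\otimes n},\varepsilon}(g^n)}n=\QIC_\mu(g,0),
 \qquad
 \lim_{n\to\infty}\frac{Q^*_{\varepsilon}(g^n)}n=\sup_\mu\QIC_\mu(g,0).
\]
If entanglement is added to the model of Ref.~\cite{Sur26b} while the messages stay classical, the threshold becomes $2\QIC_\mu(g,0)$ bits per instance.

\subsection{Prior works}

\paragraph{Exact thresholds.}
The closest earlier result is the classical theorem of Ref.~\cite{Sur26b}, which was preceded by the bounded-round strong converse of Ref.~\cite{TW20}. In the quantum setting, Ref.~\cite{Sur26a} finds exact worst-case rates and exponential strong converses for simultaneous and one-way messages. It covers total functions and a restricted class of relations. Our theorem concerns two-way protocols, all finite total relations and all input distributions.

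\paragraph{Direct product theorems.}
Quantum direct product theorems are known for Set Disjointness~\cite{KSW07}, for the generalized discrepancy bound~\cite{She12}, for one-way protocols~\cite{JK21}, and for a partition-type bound under product distributions~\cite{JK22}. They apply below a constant multiple of a single-instance quantity and do not locate the threshold. Without communication, Refs.~\cite{OAI26b,Jai26} also bound the probability that entangled players win more than the expected fraction of coordinates.

\paragraph{Works from information theory.}
Ref.~\cite{Tou15} proves that quantum information complexity equals amortized communication when error is measured on each coordinate separately. Its protocol applies state redistribution~\cite{DY08} to every message. State redistribution has a strong converse, even with feedback~\cite{BCT16,LWD16}. That converse concerns the transfer of a prescribed register, whereas a protocol for $g^n$ need not follow the messages of any single-instance protocol.

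\subsection{Proof techniques and comparison}

\paragraph{Proof technique.}
We regard each player's whole strategy as a tensor with one index per message. For each index we interpolate between the norm appropriate to a sender and the norm appropriate to a receiver, with a small parameter $\theta$. A strategy that uses $c$ qubits has norm at most $2^{\theta c}$. Testing one coordinate is a linear map on such tensors, so the effects of the $n$ tests multiply.

The work lies in bounding the norm of one test. By duality, this norm is governed by a generalized protocol whose steps are contractions rather than messages. We show that a step which loses squared norm $\ell$ can be implemented by actual messages at quantum information cost about $\ell/(2\theta\ln2)$. The sharp constant in this estimate is what gives the exact threshold.

\paragraph{Comparison to prior work.}
Ref.~\cite{Sur26b} conditions the transcript on success and resamples each message locally. We use no conditioning. Bounding a repeated game by a multiplicative operator norm follows the spirit of Refs.~\cite{DS14,DSV15}, and vector-valued extensions to interpolation spaces are studied in Ref.~\cite{Pis10}. The Haagerup tensor product was linked to games with one-way communication in Ref.~\cite{CJPP15}. Its self-duality plays the role of the duality between strategies and co-strategies in Ref.~\cite{GW07}. Lemma~\ref{lem:commutator} is a commutator estimate of the kind introduced in Ref.~\cite{RW83}, and Construction~\ref{con:circuit} is a linear combination of unitaries~\cite{CW12}. Aborting at a rate proportional to the information revealed resembles the odometer of Ref.~\cite{BW15}. Appendix~\ref{app:zero} adapts the low-information AND protocol of Jain, Radhakrishnan and Sen; see Ref.~\cite{BGKMT18}.

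\subsection{Organization of the paper}
\begin{description}
\item[Section~\ref{sec:setting}] fixes the model and records the facts we use.
\item[Section~\ref{sec:main}] states Theorem~\ref{thm:converse} and outlines the argument.
\item[Sections~\ref{sec:smooth}--\ref{sec:proof}] contain its proof.
\item[Section~\ref{sec:consequences}] gives the matching protocols and the amortized rates.
\item[Appendix~\ref{app:zero}] proves continuity of $\QIC_\mu(g,\varepsilon)$ at $\varepsilon=0$.
\end{description}

\section{Model and information measures}
\label{sec:setting}

All Hilbert spaces are finite-dimensional, and $\log$ has base $2$. The notation $u\lesssim v$ means $u\le Kv$ for an absolute constant $K$, and $u\asymp v$ means $u\lesssim v\lesssim u$.

\subsection{Relations and protocols}

Let $g\subseteq\mathcal X\times\mathcal Y\times\mathcal A\times\mathcal B$ be a relation on finite sets. We assume that the set $g(x,y)$ of valid output pairs is nonempty for each $(x,y)$. We call $g$ an \emph{agreement relation} if $\mathcal A=\mathcal B$ and every valid pair has equal entries. Functions whose value both players must output are examples.

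In a protocol $\pi$, Alice and Bob hold their inputs and a shared pure state that is independent of the inputs. Following a fixed schedule, they apply local unitaries and send registers $\sC_1,\dots,\sC_r$, each of dimension at least two. Each player then measures to obtain an output. The input registers serve only as controls, which is no restriction because classical inputs can be copied. The communication cost is $|\pi|=\sum_t\log\dim\sC_t$, so $r\le|\pi|$. A \emph{circuit} is a protocol without the final measurements. We write $\err_\mu(\pi)$ for the probability of an invalid output pair under $\mu$.

\subsection{Communication and information measures}

The quantity $Q^*_{\mu^{\otimes n},\varepsilon}(g^n)$ is the least cost of a protocol that is correct on all coordinates with probability at least $1-\varepsilon$ under $\mu^{\otimes n}$. For $Q^*_\varepsilon(g^n)$ this probability is required on every input.

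Let $\sA$ and $\sB$ denote all registers currently held by Alice and by Bob. Let $\sR$ be a reference register of dimension $d=|\mathcal X||\mathcal Y|$, on which nobody acts. For a nonnegative function $\nu$ on $\mathcal X\times\mathcal Y$, put
\[
 \psi_\nu=\sum_{x,y}\sqrt{\nu(x,y)}\,\ket x_\sA\ket{x,y}_\sR\ket y_\sB .
\]
Vectors need not be normalized. For a vector $\psi$ on $\sA\sR\sB$ with reduced operators $\psi_\sA,\psi_\sB$, and with $S(\rho)=-\Tr\rho\ln\rho$, define
\[
 \Theta(\psi)=S(\psi_\sB)-S(\psi_\sA)=-S(\sR\mid\sB)_\psi ,
 \qquad
 \Omega(\psi)=(\ln\psi_\sA-\ln\psi_\sB)\,\psi .
\]
Logarithms of operators are taken on their supports. The next fact follows from the Schmidt decomposition and strong subadditivity.

\begin{Fact}\label{fact:theta}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $\Theta(s\psi)=s^2\Theta(\psi)$ for $s>0$, and $|\Theta(\psi)|\le\|\psi\|^2\ln d$.
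\item Local isometries and additional shared pure states do not change $\Theta$.
\item If each player holds a copy of $j$, then $\Theta(\sum_j\psi_j\otimes\ket{j,j})=\sum_j\Theta(\psi_j)$.
\item Sending $\sC$ to Bob raises $\Theta$ by $I(\sC;\sR\mid\sB)\ge0$. Sending it to Alice lowers $\Theta$ by $I(\sC;\sR\mid\sA)\ge0$.
\end{enumerate}
\end{Fact}

The \emph{information} of a message is the absolute change it causes in $\Theta$. Let $\mathcal I(\pi,\psi)$ be the total information of the messages of $\pi$, started on $\psi$. The measures of Ref.~\cite{Tou15}, in qubits, are
\[
 \QIC_\mu(\pi)=\frac{\mathcal I(\pi,\psi_\mu)}{2\ln2},
 \qquad
 \QIC_\mu(g,\varepsilon)=\inf_{\pi:\ \err_\mu(\pi)\le\varepsilon}\QIC_\mu(\pi).
\]
Keeping copies of the inputs does not affect this infimum~\cite{LT17}. By (iii), a label known to both players can select among several protocols, padded with blank messages to a common schedule, and the informations of the branches add. In particular, $\QIC_\mu(g,\varepsilon)$ is convex in $\varepsilon$.

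Each entropy in $\Theta$ is the sum of the even $C^1$ function $-s^2\ln s^2$ over the singular values $s$ of a matrix that is linear in $\psi$. Hence $\Theta$ is $C^1$, and
\begin{equation}\label{eq:gradient}
 \frac{\mathrm d}{\mathrm ds}\Big|_{s=0}\Theta(\psi+s\delta)=2\Re\langle\Omega(\psi),\delta\rangle,
 \qquad
 \Theta(\psi)=\langle\psi,\Omega(\psi)\rangle .
\end{equation}
The map $\Omega$ is positively homogeneous and commutes with local unitaries. It satisfies $\Omega(\psi\otimes\gamma)=\Omega(\psi)\otimes\gamma$ for a shared pure state $\gamma$.

\subsection{Operator-space facts}

Let $a=(a_i)_{i\in I}$ be a finite tuple of operators with a common domain and a common target space. Its column and row norms are
\[
 \|a\|_c=\Bigl\|\sum_ia_i^\dagger a_i\Bigr\|^{1/2},
 \qquad
 \|a\|_r=\Bigl\|\sum_ia_ia_i^\dagger\Bigr\|^{1/2}.
\]
Multiplying a row by a column gives $\|\sum_ia_i\otimes b_i\|\le\|a\|_c\|b\|_r$, and likewise with $c$ and $r$ exchanged. A \emph{family} is a bounded continuous function on the strip $0\le\Re z\le1$ that is holomorphic in the interior. For $0<\theta<1$, define
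\[
 \|a\|_\theta=\inf\ \sup_{t\in\mathbb R}\ \max\{\|a(\ii t)\|_c,\ \|a(1+\ii t)\|_r\},
\]
where the infimum is over tuple-valued families with $a(\theta)=a$.

\begin{Fact}\label{fact:tuples}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $\|(a_i^\dagger)_i\|_{1-\theta}=\|a\|_\theta\le\|a\|_c^{1-\theta}\|a\|_r^\theta$.
\item If $\|a\|_\theta\le1$, any subtuple with $k$ entries has column norm at most $k^{\theta/2}$. In particular, every entry is a contraction.
\item For a probability vector $q$, the tuple $(q_i^{(1-\theta)/2}\,\id\otimes\ket i)_i$ has $\theta$-norm at most one.
\end{enumerate}
\end{Fact}
\begin{proof}
For (i), use the families $a(1-\bar z)^\dagger$ and $(\|a\|_c/\|a\|_r)^{z-\theta}a$. For (ii), apply the three-lines theorem together with $\|\cdot\|_c\le\sqrt k\,\|\cdot\|_r$. For (iii), replace $\theta$ by $z$.
\end{proof}

A \emph{wiring} $w$ is a sequence of \emph{wires} $(I_t,\theta_t)$, $1\le t\le m$, each consisting of a finite index set and a parameter in $(0,1)$. For a tensor $a\in\mathbb C^{I_1\times\dots\times I_m}$, put
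\[
 \|a\|_w=\inf\Bigl\{\prod_t\|a^t\|_{\theta_t}:\ a(i_1,\dots,i_m)=a^m_{i_m}\cdots a^1_{i_1}\Bigr\}.
\]
Here the operators $a^1_i$ have domain $\mathbb C$, the operators $a^m_i$ map to $\mathbb C$, and the intermediate spaces are arbitrary. Let $\bar w$ be $w$ with every $\theta_t$ replaced by $1-\theta_t$.

\begin{Fact}\label{fact:duality}
The function $\|\cdot\|_w$ is a norm. Its dual norm under the bilinear pairing $a\cdot b=\sum_i a(i)b(i)$ is $\|\cdot\|_{\bar w}$.
\end{Fact}

This combines two standard theorems. The norms $\|\cdot\|_\theta$ define the interpolated operator space $(C,R)_\theta$, whose dual is $(C,R)_{1-\theta}$ completely isometrically~\cite[Section~2.7]{Pis03}. The norm $\|\cdot\|_w$ is the Haagerup tensor norm of these spaces. For finite-dimensional operator spaces, $(E_m\otimes_h\dots\otimes_hE_1)^*=E_m^*\otimes_h\dots\otimes_hE_1^*$ isometrically; see Ref.~\cite{ER91} or Ref.~\cite[Chapter~5]{Pis03}.

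A \emph{$\theta$-step} is an operator
\[
 M=\sum_ia_i\otimes b_i,\qquad \|a\|_\theta<1,\quad\|b\|_{1-\theta}<1,
\]
where $a_i$ acts on $\sA$ and $b_i$ on $\sB$. Its adjoint is a $(1-\theta)$-step. We call the step \emph{controlled} if $a$ is a direct sum of such tuples over Alice's input and $b$ is a direct sum over Bob's input.

\section{Main result}
\label{sec:main}

For a protocol $\Pi_n$ run on $\mu^{\otimes n}$, let $N$ be the number of coordinates with an invalid output pair.

\begin{Thm}[Strong converse for entangled players]\label{thm:converse}
Let $0\le\varepsilon<1$ and $0\le R<\QIC_\mu(g,\varepsilon)$. There is $\kappa=\kappa(g,\mu,\varepsilon,R)>0$ with the following properties, for all $n\ge1$ and all protocols with $|\Pi_n|\le nR$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\Pr[N\le\varepsilon n]\le2^{-\kappa n/\log(n+1)}$.
\item If $g$ is an agreement relation and $\Pi_n$ has $r$ messages, then $\Pr[N=0]\le2^{-\kappa n/\log(r+2)}$.
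\end{enumerate}
\end{Thm}

\subsection{Proof overview}

We bound the moment $\E(1-\beta)^N$ for a small $\beta>0$ and then apply Markov's inequality.

\subsubsection*{Implementing a step (Sections~\ref{sec:smooth} and~\ref{sec:step})}
By the Poisson formula, a $\theta$-step is an average of messages from Alice to Bob, with total weight $1-\theta$, and messages from Bob to Alice, with total weight $\theta$. The players realize this average coherently and abort if they fail. The Schwarz--Pick lemma bounds the \emph{difference} between the information sent in the two directions. Applying that bound throughout the strip shows that the direction of weight $\theta$ contributes little.

\subsubsection*{A sequence of steps (Section~\ref{sec:payoff})}
We give a single-instance protocol a payoff equal to its success probability minus $\lambda$ times its information. With $\theta$ slightly larger than $\lambda\beta$, the norm lost in a step pays for its implementation. The additive errors of $m$ steps remain small when $\beta\ln m$ is small, which is the source of the logarithm in the theorem.

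\subsubsection*{Testing the coordinates (Sections~\ref{sec:tensor} and~\ref{sec:proof})}
We write $\E(1-\beta)^N$ as a pairing of Alice's tensor with Bob's, with $n$ linear maps in between. Each map checks one coordinate with probability $\beta$. Fact~\ref{fact:duality} expresses the norm of such a map through sequences of steps, and the $n$ resulting bounds multiply.

\section{Smoothness of the information cost}
\label{sec:smooth}

Put $\omega(\ell)=\ell\ln(2+d/\ell)$ and $\omega(0)=0$. This function is concave and increasing. In this section and the next, fix $0<\tau\le1$ and let
\begin{equation}\label{eq:H}
 H=\ln(2+d/\tau)>1,\qquad\text{so that}\qquad\omega(\ell)\le H\ell+\tau .
\end{equation}
For $\ell<\tau$, the inequality follows from $\ell\ln(\tau/\ell)\le\tau$.

A register that is almost in a fixed pure state has little effect on $\Theta$, whoever holds it.

\begin{Lem}\label{lem:idle}
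Let $\gamma$ be a unit vector of a register $\sG$, and let $\Xi=\psi\otimes\gamma+\Xi'$ have norm at most $3$. Suppose $(\id\otimes\bra\gamma)\Xi'=0$ and $\|\Xi'\|^2=\ell$. For every division of $\sG$ between the players,
\[
 |\Theta(\Xi)-\Theta(\psi)|\lesssim\omega(\ell).
\]
\end{Lem}
\begin{proof}
First let $\|\Xi\|=1$. Let $\sB$ exclude $\sG$, and let $h$ be the binary entropy in nats. By strong subadditivity,
\[
 S(\sR\mid\sB\sG)_\Xi\le-\Theta(\Xi)\le S(\sR\mid\sB)_\Xi .
\]
Since $\Xi_{\sR\sB}=\psi_{\sR\sB}+\Xi'_{\sR\sB}$, the right side is at most $-\Theta(\psi)+\ell\ln d+h(\ell)$.

For the left side, record coherently in a new qubit $\mathsf F$ whether $\sG$ is in the state $\gamma$. Discarding $\mathsf F$ raises the conditional entropy by $I(\mathsf F;\sR\mid\sB\sG)\le2h(\ell)$. It leaves a state that is block diagonal on $\sG$, whose conditional entropy is at least $-\Theta(\psi)-\ell\ln d$. Thus $|\Theta(\Xi)-\Theta(\psi)|\le\ell\ln d+2h(\ell)$. The general case follows by rescaling and $h(p)\le p\ln(e/p)$.
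\end{proof}

\begin{Lem}\label{lem:gradient}
Let $\|\psi\|,\|\xi\|\le1$.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $\|\Omega(\psi)-\Omega(\xi)\|^2\lesssim H(H\|\psi-\xi\|^2+\tau)$.
\item Suppose a message has information $c$ on $\psi$. If $\Omega$ and $\Omega'$ refer to the ownership of the registers before and after it, then $\|\Omega'(\psi)-\Omega(\psi)\|^2\lesssim H(c+\tau)$.
\end{enumerate}
\end{Lem}
\begin{proof}
We first show that, for every vector $\delta$,
\begin{equation}\label{eq:taylor}
 |\Theta(\psi+\delta)-\Theta(\psi)-2\Re\langle\Omega(\psi),\delta\rangle|\lesssim H\|\delta\|^2+\tau .
\end{equation}
Let $\|\delta\|\le1$ and $\varphi(s)=\Theta(\psi+s\delta)$. For $0<s\le\frac12$, apply Lemma~\ref{lem:idle} to the vector $\bigl((\psi+2s\delta)\otimes\ket{00}+\psi\otimes\ket{11}\bigr)/\sqrt2$, with $\gamma=(\ket{00}+\ket{11})/\sqrt2$ shared between the players. By Fact~\ref{fact:theta}(iii),
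\[
 |\varphi(2s)-2\varphi(s)+\varphi(0)|\lesssim\omega(s^2\|\delta\|^2).
\]
Telescoping the quotients $2^k(\varphi(2^{-k})-\varphi(0))$ gives
\[
 |\varphi(1)-\varphi(0)-\varphi'(0)|\lesssim\sum_{k\ge1}2^k\omega(4^{-k}\|\delta\|^2)\lesssim\omega(\|\delta\|^2),
\]
because $\omega(4^{-k}\ell)\le4^{-k}(1+2k)\omega(\ell)$. This proves \eqref{eq:taylor} for $\|\delta\|\le1$. For larger $\delta$, divide both vectors by $\|\delta\|$ and use $\omega(1)\le H$.

Next, if $2\Re\langle v,\delta\rangle\le\alpha\|\delta\|^2+\alpha'$ for all $\delta$, then the choice $\delta=v/\alpha$ shows that $\|v\|^2\le\alpha\alpha'$. It therefore suffices to establish such an inequality in each case.

For (i), expand $\Theta(\xi+\delta)$ at $\xi$ and at $\psi$, and expand $\Theta(\xi)$ at $\psi$. By \eqref{eq:taylor},
\[
 |2\Re\langle\Omega(\xi)-\Omega(\psi),\delta\rangle|\lesssim H\|\delta\|^2+H\|\psi-\xi\|^2+\tau .
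\]
For (ii), the information of the message is nonnegative on $\psi-\delta$. With $v=\pm(\Omega'(\psi)-\Omega(\psi))$ according to the direction of the message, \eqref{eq:taylor} gives $2\Re\langle v,\delta\rangle-c\lesssim H\|\delta\|^2+\tau$.
\end{proof}

\section{Implementing a step by messages}
\label{sec:step}

This section proves the central estimate.

\begin{Prop}\label{prop:step}
There is an absolute constant $K$ with the following property. Let $M$ be a $\theta$-step, $\|\psi\|\le1$ and $0<\eta\le\frac12$. Then $\ell=\|\psi\|^2-\|M\psi\|^2$ is nonnegative, and some circuit maps $\psi$ to
\[
 M\psi\otimes\gamma\otimes\ket{00}+\Xi'\otimes\ket{11},
\]
where Bob holds the unit vector $\gamma$ and each player holds one of the last two qubits. The information of the circuit on $\psi$ is at most
\[
 \frac{\ell}{(1-\eta)\min\{\theta,1-\theta\}}+K\Bigl(\frac{H\ell}\eta+\tau\Bigr).
\]
If $M$ is controlled, the circuit uses the inputs only as controls.
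\end{Prop}

By exchanging the players, we may assume $\theta\le\frac12$. By padding with zeros, we may assume that all operators are square. Choose families with $a(\theta)=a$ and $b(\theta)=b$ such that, for all real $t$,
\[
 \|a(\ii t)\|_c,\ \ \|b(\ii t)\|_r,\ \ \|a(1+\ii t)\|_r,\ \ \|b(1+\ii t)\|_c\ \le\ 1 .
\]
For a controlled step, take direct sums of such families. Put
\[
 M_z=\sum_ia_i(z)\otimes b_i(z),\qquad \ell(z)=\|\psi\|^2-\|M_z\psi\|^2 .
\]

\subsection{A circuit with two messages}

The harmonic measure of the strip at $z=\sigma+\ii s$ has density $P_\sigma(t-s)$ at $\ii t$ and density $P_{1-\sigma}(t-s)$ at $1+\ii t$, where
\[
 P_\sigma(t)=\frac{\sin\pi\sigma}{2(\cosh\pi t-\cos\pi\sigma)} .
\]
For a boundary point $\zeta$, let $k(\zeta)=|\Theta(M_\zeta\psi)-\Theta(\psi)|\le2\ln d$. For interior $z$, let
\[
 k_0(z)=\int k(\ii t)P_\sigma(t-s)\,\mathrm dt,
 \qquad
 k_1(z)=\int k(1+\ii t)P_{1-\sigma}(t-s)\,\mathrm dt .
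\]

\begin{construction}[The circuit $U_z$]\label{con:circuit}
The triple $(M_z,k_0(z),k_1(z))$ is the mean of a bounded function with values in a finite-dimensional space. Hence there are finitely many boundary points $\zeta_j$ and probabilities $p_j$ with
\[
 M_z=\sum_jp_jM_{\zeta_j},\qquad k_e(z)=\sum_{j:\,\Re\zeta_j=e}p_jk(\zeta_j)\quad(e=0,1).
\]
The players share $\sum_j\sqrt{p_j}\ket{j,j}$. Alice holds a message register $\sC$, Bob holds a message register $\sC'$, and each has one extra qubit. These four registers start in a basis state $\ket0$. Alice sends $\sC$, and then Bob sends $\sC'$.

If $\Re\zeta_j=0$, Alice applies $\sum_ia_i(\zeta_j)\otimes\ket i\bra0$ to $\sA\sC$ before sending, and Bob applies $\sum_ib_i(\zeta_j)\otimes\ket0\bra i$ to $\sB\sC$ on receipt. Both operators are contractions. Each is implemented as the $\bra0\cdot\ket0$ block of a unitary that also acts on the player's extra qubit. If $\Re\zeta_j=1$, the players do the same with $\sC'$ and with their roles exchanged.
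\end{construction}

Let $\sG$ consist of all the new registers, and let $\gamma$ be their initial state. Then $(\id\otimes\bra\gamma)U_z(\xi\otimes\gamma)=M_z\xi$ for every $\xi$. So $M_z$ is a contraction, and
\begin{equation}\label{eq:block}
 U_z(\psi\otimes\gamma)=M_z\psi\otimes\gamma+\Xi',
 \qquad(\id\otimes\bra\gamma)\Xi'=0,\qquad\|\Xi'\|^2=\ell(z).
\end{equation}

\begin{Lem}\label{lem:costs}
Let $c_0,c_1$ be the informations of the two messages of $U_z$ on $\psi$. Then
\[
 |c_0-k_0(z)|+|c_1-k_1(z)|+\bigl|c_0-c_1-\Theta(M_z\psi)+\Theta(\psi)\bigr|\lesssim H\ell(z)+\tau .
\]
\end{Lem}
\begin{proof}
In branch $j$, one of the two messages is blank. The information of the other is within $O(\omega(\ell(\zeta_j)))$ of $k(\zeta_j)$, by Lemma~\ref{lem:idle}. Convexity of the squared norm gives $\sum_jp_j\ell(\zeta_j)\le\ell(z)$. Fact~\ref{fact:theta}(iii) and concavity of $\omega$ now bound the first two terms by $O(\omega(\ell(z)))$. The difference $c_0-c_1$ is the total change of $\Theta$, so Lemma~\ref{lem:idle} applied to \eqref{eq:block} gives the same bound for the third term. Conclude with \eqref{eq:H}.
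\end{proof}

\subsection{The difference between the two directions}

\begin{Lem}\label{lem:commutator}
For interior $z$ with $\Re z=\sigma$, and $\psi'=M_z\psi$,
\[
 \bigl|\langle\Omega(\psi'),M_z\psi\rangle-\langle\psi',M_z\Omega(\psi)\rangle\bigr|\le\frac\pi{\sin\pi\sigma}\,\ell(z).
\]
\end{Lem}
\begin{proof}
By homogeneity and $\|\psi'\|\le\|\psi\|$, it suffices to prove for all unit vectors $\xi,\psi$ that
\begin{equation}\label{eq:commutator}
 \bigl|\langle\Omega(\xi),M_z\psi\rangle-\langle\xi,M_z\Omega(\psi)\rangle\bigr|
 \le\frac\pi{\sin\pi\sigma}\bigl(1-|\langle\xi,M_z\psi\rangle|^2\bigr).
\end{equation}
Fix one of the cuts $\sA:\sR\sB$ and $\sA\sR:\sB$, and view vectors as matrices across it. Let $\psi^{[\alpha]}$ be $\psi$ with each nonzero Schmidt coefficient raised to the complex power $\alpha$. Put $M(z_1,z_2)=\sum_ia_i(z_1)\otimes b_i(z_2)$ and
\[
 f(z_1,z_2)=\bigl\langle\xi^{[1+\bar z_1-\bar z_2]},\ M(z_1,z_2)\,\psi^{[1-z_1+z_2]}\bigr\rangle .
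\]
This function is bounded and continuous on the product of two closed strips, and holomorphic inside.

\proofstep{Boundary values.}
We check that $|f|\le1$ when both real parts lie in $\{0,1\}$. If they are equal, both vectors have unit norm and $M(z_1,z_2)$ is a contraction. If $(\Re z_1,\Re z_2)=(0,1)$, both tuples have column norm at most one. Then $\sum_i\|a_i(z_1)u\|\,\|b_i(z_2)v\|\le\|u\|\|v\|$ for all $u,v$, so $M(z_1,z_2)$ does not increase the trace norm. The vector on the right has trace norm one and the vector on the left has operator norm one, so $|f|\le1$. The case $(1,0)$ follows by taking adjoints. The maximum principle in each variable now gives $|f|\le1$ everywhere.

\proofstep{Derivatives.}
A conformal map from the strip to the unit disc that sends $z$ to $0$ has derivative of modulus $\pi/(2\sin\pi\sigma)$ at $z$. Transfer $f$ to the bidisc and apply the Schwarz--Pick lemma on the discs $\zeta\mapsto(e^{\ii\alpha_1}\zeta,e^{\ii\alpha_2}\zeta)$. At the point $(z,z)$, this gives
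\[
 |\partial_1f|+|\partial_2f|\le\frac\pi{2\sin\pi\sigma}\bigl(1-|\langle\xi,M_z\psi\rangle|^2\bigr).
\]
For the cut $\sA:\sR\sB$, differentiation at $(z,z)$ yields
\[
 (\partial_1-\partial_2)f=\langle\xi,(\partial_1M-\partial_2M)\psi\rangle
 +\langle(\ln\xi_\sA)\xi,M_z\psi\rangle-\langle\xi,M_z(\ln\psi_\sA)\psi\rangle .
\]
For the other cut, the same formula holds with $\sB$ in place of $\sA$. The first term does not depend on the cut. Subtracting the two formulas proves \eqref{eq:commutator}.
\end{proof}

\begin{Lem}\label{lem:difference}
For interior $z$ with $\Re z=\sigma$, and $0<\eta\le\frac12$,
\begin{equation}\label{eq:difference}
 |k_0(z)-k_1(z)|\le\eta\bigl(k_0(z)+k_1(z)\bigr)+\frac{\pi\,\ell(z)}{\sin\pi\sigma}
 +O\Bigl(\frac{H\ell(z)}\eta+\tau\Bigr),
\end{equation}
with an absolute implied constant.
\end{Lem}
\begin{proof}
Write $\psi'=M_z\psi$. We follow $\Omega$ through the circuit $U_z$. It commutes with the local unitaries, and Lemma~\ref{lem:gradient}(ii) controls its change at the two messages. Lemma~\ref{lem:gradient}(i) then compares the final vector \eqref{eq:block} with $\psi'\otimes\gamma$. Together with Lemma~\ref{lem:costs}, this gives
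\[
 \Gamma^2:=\|U_z(\Omega(\psi)\otimes\gamma)-\Omega(\psi')\otimes\gamma\|^2
 \lesssim H\bigl(k_0(z)+k_1(z)+H\ell(z)+\tau\bigr).
\]
By \eqref{eq:gradient}, \eqref{eq:block} and unitarity,
\[
 \Theta(\psi)=\langle\psi',M_z\Omega(\psi)\rangle+\langle\Xi',U_z(\Omega(\psi)\otimes\gamma)\rangle .
\]
The last term has modulus at most $\Gamma\sqrt{\ell(z)}$, because $\Xi'$ is orthogonal to $\Omega(\psi')\otimes\gamma$. Also $\Theta(\psi')=\langle\Omega(\psi'),M_z\psi\rangle$. Lemma~\ref{lem:commutator} therefore implies
\[
 |\Theta(\psi')-\Theta(\psi)|\le\frac{\pi\,\ell(z)}{\sin\pi\sigma}+\Gamma\sqrt{\ell(z)} .
\]
Apply Lemma~\ref{lem:costs} to the left side and the arithmetic--geometric mean inequality to the last term.
\end{proof}

\subsection{The information of the second message}

To pass from the difference to the sum, we use the harmonic function
\[
 \hat\ell(z)=\|\psi\|^2+\|M\psi\|^2-2\Re\langle M\psi,M_z\psi\rangle .
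\]
It is bounded, and it satisfies $\hat\ell(z)=\ell(z)+\|M_z\psi-M\psi\|^2\ge\ell(z)$ and $\hat\ell(\theta)=\ell$. For $0<\sigma\le\frac12$, the formula for $P_\sigma$ gives
\begin{equation}\label{eq:kernel}
 P_\sigma(t)\ge P_{1-\sigma}(t)\asymp\sigma e^{-\pi|t|},\qquad
 P_\sigma(t)\lesssim\sigma e^{-\pi|t|}\ \ (|t|\ge1),\qquad
 \int_0^1P_\sigma\asymp1 .
\end{equation}

\begin{Lem}\label{lem:centre}
$k_0(\frac12)+k_1(\frac12)\lesssim H\hat\ell(\frac12)+\tau$.
\end{Lem}
\begin{proof}
Let $0<\sigma\le1/(2H)$. For $z=\sigma+\ii s$, inequality \eqref{eq:difference} with $\eta=\frac13$ gives
\begin{equation}\label{eq:line}
 k_0(z)\lesssim k_1(z)+\hat\ell(z)/\sigma+\tau .
\end{equation}
We integrate this against $\chi(s)=e^{-\pi|s|}\mathbf1\{|s|\le H\}$. By \eqref{eq:kernel} and $|s|+|t-s|\ge|t|$,
\[
 \chi(t)\lesssim(\chi*P_\sigma)(t)\lesssim e^{-\pi|t|},
 \qquad
 (\chi*P_{1-\sigma})(t)\lesssim\sigma He^{-\pi|t|}.
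\]
Moreover $P_{1/2}(t)\asymp e^{-\pi|t|}$, and the range $|t|>H$ contributes $O(e^{-\pi H}\ln d)=O(\tau)$ to $k_0(\frac12)$. Writing $\hat\ell$ as the Poisson integral of its nonnegative boundary values, we obtain from \eqref{eq:line}
\[
 k_0(\tfrac12)\le K_1\bigl(\sigma Hk_1(\tfrac12)+\hat\ell(\tfrac12)/\sigma+\tau\bigr)
\]
for an absolute constant $K_1\ge1$. The line $\Re z=1-\sigma$ gives the same inequality with $k_0$ and $k_1$ exchanged. Take $\sigma=1/(2K_1H)$, add the two inequalities and rearrange.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
By \eqref{eq:kernel}, $k_1(\theta)\lesssim\theta k_1(\frac12)$ and $\theta\hat\ell(\frac12)\lesssim\hat\ell(\theta)=\ell$. Lemma~\ref{lem:centre} thus gives $k_1(\theta)\lesssim H\ell+\tau$. Since $\pi/\sin\pi\theta\le1/\theta+O(1)$, inequality \eqref{eq:difference} at $z=\theta$ yields
\[
 (1-\eta)\bigl(k_0(\theta)+k_1(\theta)\bigr)\le\frac\ell\theta+O\Bigl(\frac{H\ell}\eta+\tau\Bigr).
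\]
By Lemma~\ref{lem:costs}, the information of $U_\theta$ obeys the claimed bound.

After $U_\theta$, Alice sends her part of $\sG$ to Bob. Bob records in two fresh qubits whether $\sG$ is in the state $\gamma$, and sends one of them to Alice. Before and after each of these two messages, $\Theta$ is within $O(\omega(\ell))$ of $\Theta(M\psi)$, by Lemma~\ref{lem:idle}. They therefore add information $O(H\ell+\tau)$.
\end{proof}

\section{The payoff of a sequence of steps}
\label{sec:payoff}

Fix $\lambda>0$ and $0<\eta\le\frac14$. From now on, $\theta$ is tied to a small number $\beta>0$ by
\begin{equation}\label{eq:theta}
 \theta=\frac{\lambda\beta}{1-2\eta}.
\end{equation}
Consider vectors of the form $\psi=\sum_{x,y}\ket x\ket{x,y}\ket y\otimes\psi_{xy}$, where $\psi_{xy}$ is a vector on the players' work registers. Let $\win(\pi,\psi)$ be $\|\psi\|^2$ times the probability that $\pi$, started on $\psi/\|\psi\|$, outputs a valid pair. Define the payoff
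\[
 \Phi(\psi)=\sup_\pi\bigl[\win(\pi,\psi)-\lambda\,\mathcal I(\pi,\psi)\bigr].
\]
It is homogeneous of degree two, and $0\le\Phi(\psi)\le\|\psi\|^2$. On the initial state,
\begin{equation}\label{eq:lagrange}
 1-\Phi(\psi_\mu)=\inf_\pi\bigl[\err_\mu(\pi)+(2\lambda\ln2)\QIC_\mu(\pi)\bigr].
\end{equation}
The players can run the circuit of Proposition~\ref{prop:step} and continue with any protocol in the branch $00$. So if this circuit has information $c$ for a controlled step $M$, then
\begin{equation}\label{eq:one-step}
 \Phi(M\psi)\le\Phi(\psi)+\lambda c .
\end{equation}

We call $\mu$ \emph{connected} if its support is the edge set of a connected bipartite graph. Inputs of marginal probability zero are ignored.

\begin{Lem}\label{lem:payoff}
Let $\mu$ be connected. There is $\beta_0=\beta_0(g,\mu,\lambda,\eta)>0$ such that the following holds whenever $m\ge1$ and $0<\beta\le\beta_0/\ln(m+2)$. Let $u_x,v_y>0$ satisfy $\E_\mu u_x^2=\E_\mu v_y^2=1$, and put $\nu(x,y)=\mu(x,y)u_xv_y$. If $\Psi$ arises from $\psi_\nu$ by at most $m$ controlled steps with parameters in $[\theta,1-\theta]$, then
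\[
 (1-\beta)\|\Psi\|^2+\beta\Phi(\Psi)\le1-\beta+\beta\bigl(\Phi(\psi_\mu)+\eta\bigr).
\]
\end{Lem}
\begin{proof}
Note that $\|\psi_\nu\|^2=1-\frac12\E_\mu(u_x-v_y)^2\le1$.

\proofstep{Removing the steps.}
Apply Proposition~\ref{prop:step} with $\tau=\min\{1,\eta/(2K\lambda m)\}$. Then $H$ is at most $\ln(m+2)$ times a constant depending on $d,\lambda,\eta$. For small $\beta_0$, \eqref{eq:theta} gives
\[
 \beta\lambda\Bigl(\frac1{(1-\eta)\theta}+\frac{KH}\eta\Bigr)
 \le1-\eta+\frac{K\lambda\beta H}\eta\le1-\beta .
\]
Sum \eqref{eq:one-step} over the steps. Their losses add up to $\|\psi_\nu\|^2-\|\Psi\|^2$, and hence
\begin{equation}\label{eq:removed}
 (1-\beta)\|\Psi\|^2+\beta\Phi(\Psi)\le(1-\beta)\|\psi_\nu\|^2+\beta\Phi(\psi_\nu)+\beta\eta/2 .
\end{equation}

\proofstep{Removing the weights.}
If $\|\psi_\nu\|^2\le1-\beta$, the right side of \eqref{eq:removed} is at most $1-\beta+\beta\eta/2$, and we are done. Otherwise $\E_\mu(u_x-v_y)^2<2\beta$. By connectivity and the normalization, all $u_x$ and $v_y$ then equal $1+O_\mu(\sqrt\beta)$.

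Let Alice multiply by $\sqrt{(1-\beta)u_x/\max u}$ and Bob by $\sqrt{(1-\beta)v_y/\max v}$. This is a controlled $\frac12$-step with a single index. It maps $\psi_\mu$ to $s\psi_\nu$ with $s=1-O_\mu(\sqrt\beta)$, and its loss is $O_\mu(\sqrt\beta)$. Apply Proposition~\ref{prop:step} and \eqref{eq:one-step} with a fixed $\tau\le\eta/(4K\lambda)$. For small $\beta_0$, we obtain $\Phi(\psi_\nu)\le\Phi(\psi_\mu)+\eta/2$. Substitution in \eqref{eq:removed} finishes the proof.
\end{proof}

\section{Testing one coordinate at a time}
\label{sec:tensor}

We return to an arbitrary $\mu$ and prove the moment bound.

\begin{Prop}\label{prop:moment}
There is $\beta_1=\beta_1(g,\mu,\lambda,\eta)>0$ with the following property. Let $\Pi_n$ have $r$ messages, let $m=2r+4n+2$, and let $0<\beta\le\beta_1/\ln(m+2)$. Then
\begin{equation}\label{eq:moment}
 \E(1-\beta)^N\le4^{\theta|\Pi_n|}\Bigl(1-\beta\bigl(1-\Phi(\psi_\mu)-2\eta\bigr)\Bigr)^n .
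\end{equation}
For an agreement relation, the right side bounds $\Pr[N=0]$ already with $m=2r+4$.
\end{Prop}

\subsection{The tensors of a protocol}

Write the shared state of $\Pi_n$ as $\sum_i\sqrt{q_i}\ket i\ket i$. We may take the final measurements to be projective and absorb the last local unitaries into them. For fixed inputs, let $E_{j,o}$ be the projector for the event that Alice's $j$th output is $o$. Let $F_{j,o'}$ be the corresponding projector for Bob.

\begin{construction}[The tensors $a_{x^n}$ and $b_{y^n}$]\label{con:tensor}
Alice's tensor $a_{x^n}$ is the product of the following tuples, applied in the order listed.
\begin{enumerate}
\item The tuple $(q_i^{1/4}\ket i)_i$, with parameter $\frac12$.
\item One tuple for each message. Let $U$ be Alice's local unitary preceding that message. The tuple is $((\id\otimes\bra i)U)_i$ with parameter $\theta$ if she sends, and $((\id\otimes\ket i)U)_i$ with parameter $1-\theta$ if she receives.
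\item For $j=1,\dots,n$, a \emph{slot} of four tuples with parameters $1-\theta,\theta,1-\theta,\theta$. The first is
\[
 \bigl((1-\beta)^{\theta/2}\,\id\otimes\ket0,\ \ \beta^{\theta/2}\,\id\otimes\ket1\bigr),
\]
indexed by $\{0,1\}$, and the fourth is its adjoint. The second and third are indexed by $\{\bot\}\cup\mathcal A$. Both consist of the projectors $\id\otimes\ket0\bra0$ for $\bot$ and $E_{j,o}\otimes\ket1\bra1$ for $o\in\mathcal A$.
\item The adjoints of the tuples in items 1 and 2, in reverse order, with each parameter $\vartheta$ replaced by $1-\vartheta$.
\end{enumerate}
Bob's tensor $b_{y^n}$ is defined by the same rules from his operations.
\end{construction}

Each tensor has $m=2r+4n+2$ wires. Let $w_0$ be Alice's wiring and $\bar w_n$ be Bob's. The wirings $w_0$ and $w_n$ agree outside the slots. Let $w_j$ take its first $j$ slots from $w_n$ and its remaining slots from $w_0$.

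By Fact~\ref{fact:tuples}, a tuple for a message of dimension $D$ has norm at most $D^{\theta/2}$, and all other tuples have norm at most one. Each message occurs twice, so
\begin{equation}\label{eq:honest}
 \|a_{x^n}\|_{w_0}\le2^{\theta|\Pi_n|},\qquad\|b_{y^n}\|_{\bar w_n}\le2^{\theta|\Pi_n|}.
\end{equation}

Define slot indices $[\bot]=(0,\bot,\bot,0)$ and $[o]=(1,o,o,1)$. Let $V_{xy}$ be the matrix, indexed by a slot of Alice and a slot of Bob, whose only nonzero entries are
\[
 V_{xy}([\bot],[\bot])=(1-\beta)^{1-2\theta},\qquad
 V_{xy}([o],[o'])=\beta^{1-2\theta}\quad\text{for }(o,o')\in g(x,y).
\]
Alice's $j$th slot equals $(1-\beta)^\theta\id$ at $[\bot]$ and $\beta^\theta E_{j,o}$ at $[o]$. Contracting the two $j$th slots through $V_{x_jy_j}$ therefore gives the operator
\[
 (1-\beta)\,\id+\beta\sum_{(o,o')\in g(x_j,y_j)}E_{j,o}\otimes F_{j,o'} .
\]
Pairing the wires before the slots produces the final state of $\Pi_n$, and pairing those after the slots produces its adjoint. The full contraction of the two tensors is thus
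\begin{equation}\label{eq:contraction}
 \E\bigl[(1-\beta)^N\mid x^n,y^n\bigr].
\end{equation}

\subsection{The norm of one test}

Let $(a_x)_x$ be tensors on the wiring $w_{j-1}$. Define tensors on $w_j$ by
\[
 (T_ja)_y=\sum_x\mu(x\mid y)\,V^{(j)}_{xy}a_x ,
\]
where $V^{(j)}_{xy}$ contracts slot $j$ with the first index of $V_{xy}$.

\begin{Lem}\label{lem:test}
Let $\mu$ be connected, and let $\beta\ln(m+2)$ be sufficiently small in terms of $g,\mu,\lambda,\eta$. Put $\rho(\mu)=1-\beta(1-\Phi(\psi_\mu)-2\eta)$. For all tensors $(a_x)_x$,
\[
 \bigl(\E_y\|(T_ja)_y\|_{w_j}^2\bigr)^{1/2}\le\rho(\mu)\bigl(\E_x\|a_x\|_{w_{j-1}}^2\bigr)^{1/2}.
\]
\end{Lem}
\begin{proof}
By Fact~\ref{fact:duality}, it suffices to show that $Z=\E_\mu[(V^{(j)}_{xy}a_x)\cdot b_y]$ satisfies $|Z|\le\rho(\mu)$ whenever $\E\|a_x\|_{w_{j-1}}^2<1$ and $\E\|b_y\|_{\bar w_j}^2<1$. Choose $u_x>\|a_x\|_{w_{j-1}}$ and $v_y>\|b_y\|_{\bar w_j}$ with $\E u_x^2=\E v_y^2=1$. Factor $a_x/u_x$ and $b_y/v_y$ into tuples of norm less than one, on spaces that do not depend on the inputs.

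\proofstep{The wires outside slot $j$.}
On each such wire, the parameters of the two players sum to one. Their tuples therefore form a controlled step with parameter $\theta$, $\frac12$ or $1-\theta$. Let $\nu(x,y)=\mu(x,y)u_xv_y$. Let $\Psi$ be obtained from $\psi_\nu$ by the steps before slot $j$. Let $\Psi'$ be obtained from $\psi_\nu$ by the adjoints of the steps after slot $j$, in reverse order. Lemma~\ref{lem:payoff} applies to both vectors.

\proofstep{Slot $j$.}
Here both players have parameters $1-\theta,\theta,1-\theta,\theta$. Let $A^1,\dots,A^4$ be Alice's tuples, controlled on $x$. Their product at $[\bot]$ is a contraction $L$. Their product at $[o]$ is $(L'_o)^\dagger L_o$, where $L_o=A^2_oA^1_1$ and $L'_o=(A^4_1A^3_o)^\dagger$. By Fact~\ref{fact:tuples}(i) and (ii),
\[
 \sum_{o\in\mathcal A}L_o^\dagger L_o\le|\mathcal A|^\theta\,\id,
 \qquad
 \sum_{o\in\mathcal A}(L'_o)^\dagger L'_o\le|\mathcal A|^\theta\,\id .
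\]
Define $J,J_{o'},J'_{o'}$ in the same way for Bob. Let $P_{oo'}$ project $\sR$ onto the inputs for which $(o,o')$ is valid. Then
\[
 Z=(1-\beta)^{1-2\theta}\langle\Psi',(L\otimes J)\Psi\rangle
 +\beta^{1-2\theta}\sum_{o,o'}\bigl\langle P_{oo'}(L'_o\otimes J'_{o'})\Psi',\ P_{oo'}(L_o\otimes J_{o'})\Psi\bigr\rangle .
\]
The operators $|\mathcal A|^{-\theta}L_o^\dagger L_o$ and $|\mathcal B|^{-\theta}J_{o'}^\dagger J_{o'}$ are dominated by the elements of local measurements. Measuring needs no message, so
\[
 \sum_{o,o'}\|P_{oo'}(L_o\otimes J_{o'})\Psi\|^2\le(|\mathcal A||\mathcal B|)^\theta\,\Phi(\Psi),
\]
and likewise for $\Psi'$. Using $|\langle\xi',\xi\rangle|\le\frac12(\|\xi\|^2+\|\xi'\|^2)$ in each term, we get
\[
 |Z|\le\frac12\sum_{\Xi=\Psi,\Psi'}\Bigl[(1-\beta)^{1-2\theta}\|\Xi\|^2+\beta^{1-2\theta}(|\mathcal A||\mathcal B|)^\theta\,\Phi(\Xi)\Bigr].
\]
By \eqref{eq:theta}, the two coefficients are $1-\beta+o(\beta)$ and $\beta+o(\beta)$ as $\beta\to0$. For small $\beta$, replacing them by $1-\beta$ and $\beta$ changes the bound by at most $\beta\eta$. Lemma~\ref{lem:payoff} now gives $|Z|\le\rho(\mu)$.
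\end{proof}

\subsection{Combining the tests}

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
Write $\mu=\sum_kp_k\mu_k$ according to the connected components of its support. Each player can determine $k$ from their own input, so $\sum_kp_k\Phi(\psi_{\mu_k})\le\Phi(\psi_\mu)$. Choose $\beta_1$ so that Lemma~\ref{lem:test} applies to every $\mu_k$.

Condition on the components $k_1,\dots,k_n$ of the $n$ inputs. Starting with $a_{x^n}$, apply $T_1,\dots,T_n$ in turn. Here $T_j$ is defined from $\mu_{k_j}$, and it replaces the variable $x_j$ by $y_j$ while $y_{<j}$ and $x_{>j}$ are held fixed. Square the inequality of Lemma~\ref{lem:test} and average over these fixed variables. This shows that $T_j$ multiplies the root mean square norm by at most $\rho(\mu_{k_j})$. Finally, pair the result with $b_{y^n}$. By \eqref{eq:honest}, \eqref{eq:contraction} and Fact~\ref{fact:duality},
\[
 \E\bigl[(1-\beta)^N\mid k_1,\dots,k_n\bigr]\le4^{\theta|\Pi_n|}\prod_j\rho(\mu_{k_j}).
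\]
Averaging over the independent components proves \eqref{eq:moment}.

\proofstep{Agreement relations.}
Replace all the slots by two wires, each with index set $\mathcal A^n$ and parameter $\frac12$. On both wires, each player's tuple consists of the projectors of their final measurement. There are now $2r+4$ wires, all $w_j$ coincide, and \eqref{eq:honest} still holds. Let $V^{(j)}_{xy}$ multiply the entry with indices $o^n,\tilde o^n$ on these wires by
\[
 \mathbf1\{o_j=\tilde o_j\}\bigl(1-\beta+\beta\,\mathbf1\{(o_j,o_j)\in g(x,y)\}\bigr).
\]
The full contraction is the expectation of $(1-\beta)^N$ times the indicator that the two output strings agree. This is at least $\Pr[N=0\mid x^n,y^n]$.

It remains to check Lemma~\ref{lem:test} for these maps. In its proof, include the first new wire among the steps defining $\Psi$, and the adjoint of the second among those defining $\Psi'$. In these two steps, tensor each player's entry with index $o^n$ by $\ket{o_j}$. This increases neither the column norm nor the row norm of any tuple, so they remain $\frac12$-steps. Let $P$ project onto the event that the recorded pair is valid. Then
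\[
 |Z|=|\langle\Psi',((1-\beta)\id+\beta P)\Psi\rangle|
 \le\frac12\sum_{\Xi=\Psi,\Psi'}\bigl[(1-\beta)\|\Xi\|^2+\beta\Phi(\Xi)\bigr],
\]
and Lemma~\ref{lem:payoff} applies as before.
\end{proof}

\section{Proof of the strong converse}
\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Let $\mathcal S$ be the set of pairs $(s,t)$ for which some protocol has $\err_\mu(\pi)\le s$ and $\QIC_\mu(\pi)\le t$. This set is convex, closed upwards, and contained in the nonnegative quadrant. The function $\QIC_\mu(g,\cdot)$ is continuous on $(0,1)$ by convexity and at $0$ by Proposition~\ref{prop:zero}. Hence $(\varepsilon,R)$ lies outside the closure of $\mathcal S$.

A linear functional with nonnegative coefficients therefore strictly separates $(\varepsilon,R)$ from this closure. It still does so if both coefficients are increased slightly, so we may take them positive. By \eqref{eq:lagrange}, there is $\lambda>0$ with
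\[
 \Delta:=1-\Phi(\psi_\mu)-\varepsilon-2\lambda R\ln2>0 .
\]
For $\beta=\beta_1/\ln(m+2)$, Markov's inequality, Proposition~\ref{prop:moment} and \eqref{eq:theta} give
\[
 \Pr[N\le\varepsilon n]\le\frac{\E(1-\beta)^N}{(1-\beta)^{\varepsilon n}}
 \le\exp\Bigl(-\beta n\Bigl[1-\Phi(\psi_\mu)-2\eta-\frac\varepsilon{1-\beta}-\frac{2\lambda R\ln2}{1-2\eta}\Bigr]\Bigr).
\]
Choose $\eta$ and then $\beta_1$ small enough that the bracket is at least $\Delta/2$. These choices do not depend on $n$ or $\Pi_n$. The bound becomes
\[
 \exp\Bigl(-\frac{\beta_1\Delta\,n}{2\ln(m+2)}\Bigr).
\]
Since $r\le nR$, we have $m\le(2R+4)n+2$, which proves (a). For an agreement relation, the same bound holds for $\Pr[N=0]$ with $m=2r+4$, which proves (b).
\end{proof}

\section{Consequences for communication complexity}
\label{sec:consequences}

The matching protocols come from the compression theorem of Ref.~\cite{Tou15}. We state it with exponentially small error. This form follows by using, for each message, the one-shot state redistribution protocol of Ref.~\cite{BCT16} with the equipartition estimate of Ref.~\cite{TCR09}.

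\begin{Fact}\label{fact:compression}
Fix $\pi$, $\mu$ and $\delta>0$. For all large $n$, there is a protocol of cost at most $n(\QIC_\mu(\pi)+\delta)$, with as many messages as $\pi$, that simulates $n$ independent runs of $\pi$. Under $\mu^{\otimes n}$, the two joint distributions of inputs and outputs are within $2^{-\Omega(n)}$ in total variation.
\end{Fact}

\begin{Prop}\label{prop:upper}
If $R>\QIC_\mu(g,\varepsilon)$, there are protocols with $|\Pi_n|\le nR$ and $\Pr[N\le\varepsilon n]\ge1-2^{-\Omega(n)}$ for all large $n$.
\end{Prop}
\begin{proof}
Choose $\pi$ with $\err_\mu(\pi)\le\varepsilon$ and $\QIC_\mu(\pi)<R$. If $\varepsilon>0$, mix in a zero-error protocol with small probability to make the error strictly less than $\varepsilon$. Apply Fact~\ref{fact:compression} and, when $\varepsilon>0$, the Chernoff bound.
\end{proof}

\subsection{Distributional communication}

\begin{Cor}\label{cor:distributional}
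For all $\mu$ and $0<\varepsilon<1$, $\ \lim_nQ^*_{\mu^{\otimes n},\varepsilon}(g^n)/n=\QIC_\mu(g,0)$.
\end{Cor}
\begin{proof}
At a rate below $\QIC_\mu(g,0)$, Theorem~\ref{thm:converse} makes $\Pr[N=0]$ tend to zero. At a rate above it, Proposition~\ref{prop:upper} makes this probability tend to one.
\end{proof}

\subsection{Worst-case communication}

\begin{Cor}\label{cor:worst}
For all $0<\varepsilon<1$, $\ \lim_nQ^*_\varepsilon(g^n)/n=\sup_\mu\QIC_\mu(g,0)$.
\end{Cor}
\begin{proof}
The lower bound follows from Corollary~\ref{cor:distributional}. For the upper bound, fix $0<\delta<1$. By compactness, there is a finite set of full-support distributions such that every distribution $p$ satisfies $(1-\delta)p\le\mu$ pointwise for some $\mu$ in the set.

The players exchange their inputs on $\lceil\sqrt n\rceil$ publicly sampled coordinates. With probability $1-o(1)$, the resulting empirical distribution $p$ is within $o(1)$ of the joint type of their inputs. They select $\mu\ge(1-\delta)p$ from the set. They then append publicly known pairs to obtain $n'=\lceil n/(1-\delta)\rceil$ pairs of joint type $\mu+o(1)$, and apply a public random permutation.

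The new input is uniform on a type class of $\mu^{\otimes n'}$-probability $2^{-o(n)}$. The protocol of Proposition~\ref{prop:upper} at rate $\QIC_\mu(g,0)+\delta$ thus fails on it with probability $2^{o(n)-\Omega(n)}$. All estimates are uniform in the original input. Letting $\delta\downarrow0$ completes the proof.
\end{proof}

\subsection{Classical messages}

Consider the protocols of Ref.~\cite{Sur26b}, in which the public history determines the sender of each bit. Allow the players to share an entangled state and to generate their bits and outputs by local measurements.

\begin{Cor}\label{cor:classical}
Suppose such protocols use at most $nR$ bits in the worst case. If $R<2\QIC_\mu(g,0)$, then $\Pr[N=0]\le2^{-\Omega(n/\log n)}$. If $R>2\QIC_\mu(g,0)$, then $\Pr[N=0]\to1$ is achievable.
\end{Cor}
\begin{proof}
The second claim follows from Proposition~\ref{prop:upper} by teleportation. For the first, let a protocol succeed with probability $p$. Fix its public randomness without lowering $p$, and pad it to exactly $c\le nR$ bits.

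Run $n$ independent copies in lockstep. Let $n_t$ be the number of copies in which Alice sends the $t$th bit. Some sequence $(n_t)_{t\le c}$ occurs together with success in all copies with probability at least $p^n/(n+1)^c$. Use this sequence as a fixed schedule, and let the players give up if the run departs from it. Superdense coding needs at most $n/2+1$ qubits for each $t$. We obtain a quantum protocol for $n^2$ instances at rate at most $R/2+o(1)$. For large $n$, Theorem~\ref{thm:converse} gives
\[
 p^n\le(n+1)^{nR}\,2^{-\kappa n^2/\log(n^2+1)} .
\]
Taking $n$th roots proves the claim.
\end{proof}

\appendix
\section{Continuity at zero error}
\label{app:zero}

\begin{Prop}\label{prop:zero}
For $0<\varepsilon\le\frac14$,
\[
 0\le\QIC_\mu(g,0)-\QIC_\mu(g,\varepsilon)\lesssim\sqrt\varepsilon\,\ln(2+d/\varepsilon).
\]
\end{Prop}
\begin{proof}
Run a protocol with error at most $\varepsilon$, recording its outputs $o,o'$ coherently. The final vector is $\psi_{\mathrm{good}}+\psi_{\mathrm{bad}}$, split according to whether $(o,o')\in g(x,y)$, and $\|\psi_{\mathrm{bad}}\|^2\le\varepsilon$. We detect the second part exactly and then repair it.

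\proofstep{Detection.}
Let $L$ be an even integer with $\varepsilon^{-1/2}\le L\le\varepsilon^{-1/2}+2$. Alice prepares a qubit in the state $\ket0$, and the players repeat the following $L$ times.
\begin{enumerate}[nosep]
\item Alice rotates the qubit through the angle $90^\circ/L$ in the real plane.
\item She sends a register that contains $(x,o)$ if the qubit is $1$ and is blank otherwise.
\item Bob applies the phase $-1$ if the register is not blank and $(o,o')\in g(x,y)$. He returns the register, and Alice uncomputes it.
\end{enumerate}
On $\psi_{\mathrm{bad}}$ no phase is applied, so the qubit ends in $\ket1$. On $\psi_{\mathrm{good}}$ each repetition acts on the qubit as the same reflection. There the qubit returns to $\ket0$ after every second repetition, and it ends in $\ket0$.

\proofstep{Repair.}
Alice sends $x$ if the qubit is $1$, and a blank otherwise. Bob answers a nonblank message with $y$, and a blank with a blank. If the inputs were exchanged, the players output a fixed element of $g(x,y)$. Otherwise they keep their outputs. The resulting protocol has error zero.

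Each of the $2L+2$ added messages is blank except on a component of squared norm at most $\varepsilon+\sin^2(90^\circ/L)\le4\varepsilon$. Apply Lemma~\ref{lem:idle} with $\sG$ equal to the message register, both before and after it is sent. Each message then has information $O(\omega(4\varepsilon))$, and the total is $O(\sqrt\varepsilon\,\ln(2+d/\varepsilon))$.
\end{proof}

\end{document}
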